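\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\uno}{\mathbf 1}
\newcommand{\Bord}{\mathsf{Bord}_n^{\mathsf{fr}}}
\newcommand{\Tang}{\mathsf{Tang}_{n\subset n+k}^{\mathsf{fr}}}
\newcommand{\Comp}{\mathsf{Comp}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Surj}{\mathsf{Surj}}
\newcommand{\kEnd}{k\mathsf{End}}
\DeclareMathOperator{\Map}{\mathsf{Map}}
\DeclareMathOperator{\Fun}{\mathsf{Fun}}
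\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Sq}{\mathsf{Sq}}
\DeclareMathOperator{\Cub}{\mathsf{Cub}}
\DeclareMathOperator{\Grid}{\mathsf{Grid}}
\DeclareMathOperator{\core}{\mathsf{core}}
\DeclareMathOperator{\obj}{\mathsf{obj}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The cobordism hypothesis via cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tangle hypothesis and the cobordism hypothesis, with no conjectural input, by cutting tangles along coordinate hyperplanes and inducting on the ambient dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a short proof of the cobordism hypothesis of Baez and Dolan \cite{BD}, in the form given to it by Lurie \cite{Lu}. Ayala and Francis \cite{AF1} deduce that statement from a conjecture about factorization homology with adjoints. We do not assume their conjecture, and we use no stratified spaces, factorization homology or Morse theory. Our model is the computation of the homotopy type of cobordism categories by scanning \cite{GMTW,BM,SP}, which is the case where the target is a groupoid. The two arguments line up as follows.

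\medskip
\begin{center}
\begin{tabular}{|p{5.2cm}|p{6.2cm}|}
\hline
{\bf Scanning} & {\bf This paper}\\ \hline
The target is a space. & The target is the cubical nerve of a higher category with adjoints.\\ \hline
Paths can be reversed. & Cubes can be rotated.\\ \hline
In a small box, a submanifold is a graph. & In a small box, a tangle is a graph.\\ \hline
A graph is flattened by a linear homotopy. & A graph is flattened by induction on the dimension.\\ \hline
\end{tabular}
\end{center}
\medskip

A general target is harder because a manifold can be tangent to the hyperplanes along which we cut it, and in families these tangencies are arbitrarily complicated. Lurie's outline \cite{Lu} controls them with an index filtration and framed functions, whose space is contractible by \cite{EM}. Grady and Pavlov \cite{GP1,GP2} combine a locality theorem with an induction over handles. Ayala and Francis integrate over all stratifications at once; their tangle category is then corepresentable, and the Yoneda lemma finishes the proof. The weight there falls on the conjecture, which is modeled on a full faithfulness statement since withdrawn for $n\geq 3$ (see the erratum to \cite{AFR}). They treat one-dimensional tangles unconditionally in \cite{AF2}.

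We leave the tangencies unclassified, and rely on the following principle.
\begin{itemize}
\item[~] When all coordinate directions are treated alike, cutting the graph of a map is the same as cutting its domain along level sets of its components.
\end{itemize}
A tangle is locally a graph over a coordinate plane of smaller dimension than the ambient space. The principle therefore sets up an induction, which ends with diagonal lines in coordinate $2$-planes. A diagonal line says that a horizontal arrow and a vertical arrow are companions. Adjoints enter only to make this possible for lines of either slope.

\begin{theorem}[Cobordism hypothesis]\label{main}
Let $\fX$ be a symmetric monoidal $(\infty,n)$-category with duals and adjoints. Evaluation at the framed point is an equivalence
\[
\Fun^{\otimes}(\Bord,\fX)\xrightarrow{\ \simeq\ }\obj(\fX).
\]
\end{theorem}

This is the main theorem of \cite{AF1} with its hypothesis removed. As there, it is obtained by letting $k\to\infty$ in the following.

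\begin{theorem}[Tangle hypothesis]\label{tangle}
Let $k\geq1$ and $n\geq 0$, and let $(\cC,\uno)$ be a pointed $(\infty,n+k)$-category with adjoints. Evaluation at the tangle $\{0\}\subset\RR^k$ is an equivalence
\[
\Fun_*(\Tang,\cC)\xrightarrow{\ \simeq\ }\kEnd_\cC(\uno).
\]
\end{theorem}

\subsection{Notation}
\begin{itemize}
\item An $(\infty,N)$-category \emph{has adjoints} if its $i$-morphisms have both adjoints for $0<i<N$.
\item $c_i$ is the $i$-cell, and $\kEnd_\cC(\uno)$ is the space of $k$-endomorphisms of $\uno$.
\item $\fB^k$ and $\Omega^k$ are $k$-fold delooping and looping.
\item For a vector $y$ or a vector-valued map $L$, the symbols $y_I$ and $L_I$ denote the components indexed by $I$.
\item $\Surj_I\subset\Hom(\RR^N,\RR^k)$ is the open set of $L$ with $L_I$ surjective. We omit $I$ when $I=\{1,\dots,k\}$.
\end{itemize}

\subsection{Overview of the inputs}
From topology we use Sard's theorem, tubular neighborhoods and isotopy extension. From category theory we quote four facts about the Gray tensor product, stated in \S\ref{gray}. None of them concerns manifolds; some are at present available only as preprints. We present tangles and bordisms as multisimplicial spaces, as in \cite{Lu,CS}; Remark~\ref{models} relates this to the presentation in \cite{AF1}.

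Several ideas are borrowed. Cubical cobordism categories appear in \cite{BM,CS,SP}. Lemma~\ref{locality} is a version of the locality theorem of \cite{GP1}. Companions are due to Grandis and Par\'e \cite{GrP}, and were made homotopy coherent by Ruit \cite{Ru}. Folding cubes into globes goes back to the strict theory \cite{ABS}. The passage from tangles to bordisms follows \cite{AF1}. What we believe to be new is the flattening theorem, Theorem~\ref{flat}, and its use to prove Theorem~\ref{tangle}.

\section{Preliminaries}

\subsection{Multisimplicial spaces}
An \emph{$N$-uple space} is a presheaf of spaces on $\Delta^N$. Fixing the degrees in some directions gives a \emph{slice} in the remaining ones. Directions can be permuted, and can be reversed using the involution of $\Delta$. We write $\boxtimes$ for the external product. A \emph{double Segal space} is a $2$-uple space that is Segal in both directions; the first direction is horizontal and the second vertical.

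For $j<l$, call $Y$ \emph{$(j,l)$-globular} if its slice $p_j=0$ is constant in direction $l$. Call it \emph{globular} if this holds for all $j<l$. Thus $(\infty,N)$-categories are the complete globular Segal objects. The inclusion of $(j,l)$-globular objects has a right adjoint
\[
(c_{jl}Y)_p=Y_p\underset{(Y_{p|p_j=0})^{p_j+1}}{\times}(Y_{p|p_j=p_l=0})^{p_j+1},
\]
which preserves the Segal conditions. Apply these functors for $l=N,N-1,\dots,2$ and, for each $l$, for $j=1,\dots,l-1$. Each step preserves the conditions already imposed. So the composite, denoted $\core$, is right adjoint to the inclusion of globular objects.

Let $\Comp$ be the bisimplicial set of monotone maps $[p]\times[q]\to[1]$. It contains a horizontal and a vertical copy of $\Delta^1$, and two nondegenerate squares. A \emph{companion} of a vertical arrow in a double Segal space is a horizontal arrow together with two \emph{binding squares} of these shapes, whose horizontal and vertical composites are both degenerate. In particular, a vertical arrow that extends to a map from $\Comp$ has a companion. A double Segal space \emph{has companions} if all its vertical arrows do.

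\begin{definition}
An $N$-uple space $X$ is a \emph{test object} if it is Segal in each direction and the following holds. For every slice $Z$ of $X$ in two directions, each possibly reversed, the restriction maps
\[
Z_{1,0}\longleftarrow\Map(\Comp,Z)\longrightarrow Z_{0,1}
\]
are equivalences. A map is a \emph{local equivalence} if $\Map(-,X)$ inverts it for every test object $X$. A square is a \emph{local pushout} if every such $\Map(-,X)$ takes it to a pullback.
\end{definition}

\begin{observation}\label{closure}
Local equivalences satisfy two-out-of-three. They are closed under colimits, and under permuting or reversing directions. Slices of test objects are test objects, so a map is a local equivalence if all its slices in a given set of directions are. Hence an external product of local equivalences is a local equivalence.
\end{observation}

\subsection{The cubical nerve}\label{gray}
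We quote the following facts.
\begin{enumerate}
\item[(G1)] The Gray tensor product $\otimes$ is a biclosed monoidal structure on $(\infty,\omega)$-categories. Its unit is the point, and $[q]\otimes[p]$ is the usual gaunt $2$-category of lax squares \cite{Ca}, \cite[\S1.4]{Lo}. For an $(\infty,2)$-category $\cD$, put $\Sq(\cD)_{p,q}=\Map([q]\otimes[p],\cD)$.
\item[(G2)] Collapsing each $A\otimes\{i\}$ in $A\otimes[p]$ gives, naturally in $A$ and $[p]$, the category with objects $0,\dots,p$ and $\Hom(i,i')=A^{i'-i}$ for $i\leq i'$ \cite[\S1.4]{Lo}. In particular $\core\Sq(\cD)=\cD$.
\item[(G3)] Suppose the $i$-morphisms of $\cC$ have both adjoints for $0<i<m$. Then the $i$-morphisms of either internal hom from $[1]$ to $\cC$ have both adjoints for $0<i<m-1$ \cite[\S7]{JFS}; see also \cite[\S6.1]{Ma}.
\item[(G4)] Let $Z$ be a double Segal space with companions that is complete in the vertical direction. For every $(\infty,2)$-category $\cD$, restriction is an equivalence $\Map(Z,\Sq\cD)\to\Map(\core Z,\cD)$.
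\end{enumerate}
Fact (G4) is the two-dimensional case of Loubaton's effectivity theorem \cite[\S3.4]{Lo}; see also \cite{LR}. That theorem identifies $Z$ with the directed \v Cech nerve of its image under the left adjoint of $\Sq$. So $\core Z$ maps to this image fully faithfully and essentially surjectively, which is the statement above.

\begin{lemma}\label{fold}
Fact {\rm(G4)} holds without the completeness assumption.
\end{lemma}

\begin{proof}
Form $\widehat Z$ by Rezk completing each $Z_{p,\bullet}$. The binding squares of an invertible vertical arrow are vertically invertible. Pasting such squares to the ends of a horizontal arrow shows that invertible arrows lift along the source--target map $Z_{1,\bullet}\to Z_{0,\bullet}\times Z_{0,\bullet}$. Completion is characterized by being fully faithful and essentially surjective, so it preserves pullbacks along this map and along its two components. Thus $\widehat Z$ is a double Segal space with companions, and $\core Z\to\core\widehat Z$ is surjective on objects and a completion on each hom. So $\Map(-,\cD)$ inverts this last map, while $\Map(-,\Sq\cD)$ inverts $Z\to\widehat Z$.
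\end{proof}

The \emph{rotation} of a double Segal space $Z$ is $(rZ)_{p,q}=Z_{q^{\mathrm{op}},p}$.

\begin{lemma}\label{rotate}
There is an equivalence $r\Sq(\cD)\simeq\Sq(\cD)$, natural in $(\infty,2)$-categories $\cD$ with adjoints.
\end{lemma}

\begin{proof}
Exchanging the two factors of $[q]\otimes[p]$ reverses its $2$-cells, so $\core r\Sq(\cD)=\cD$. A vertical arrow of $r\Sq(\cD)$ is a morphism of $\cD$ read backwards. An adjoint of that morphism is a companion, bound by the unit and counit. So (G4) extends the identity of $\cD$ to a natural map $\rho\colon r\Sq(\cD)\to\Sq(\cD)$.

This map is an equivalence on objects and on horizontal arrows. Pasting with binding squares identifies the squares with a given boundary with a space of $2$-cells in the core, so $\rho$ is an equivalence on these spaces too. The vertical arrows from one object to another form an $\infty$-category, whose morphisms are the squares with degenerate top and bottom. On this $\infty$-category $\rho$ is therefore fully faithful. It is essentially surjective because every morphism of $\cD$ is both a left and a right adjoint. Hence $\rho$ is an equivalence on vertical arrows, and so on all squares.
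\end{proof}

The \emph{cubical nerve} of an $(\infty,N)$-category $\cC$ is
\[
(\square\cC)_p=\Map([p_N]\otimes\dots\otimes[p_1],\cC).
\]
It is Segal in each direction by (G1). Iterating (G2) gives $\core\square\cC=\cC$.

\begin{prop}\label{nerve}
Suppose $\cC$ has adjoints. Then every slice of $\square\cC$ in two directions $j<l$ has the form $\Sq(\cD)$ for some $\cD$ with adjoints, and $\square\cC$ is a test object.
\end{prop}

\begin{proof}
A slice in directions $j,j+1$ is $\Sq(\cD)$, where $\cD$ is the underlying $(\infty,2)$-category of an internal hom from $N-2$ simplices, taken successively, into $\cC$. The internal hom from $[p]$ is an iterated pullback of those from $[1]$ and $[0]$, and the existence of adjoints passes to limits. So $\cD$ has adjoints by (G3).

By naturality in Lemma~\ref{rotate}, $\square\cC$ is equivalent to its own rotation in any two adjacent directions. Successive rotations move direction $l$, unreversed, to position $j+1$. This proves the first claim.

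Now $\Comp=\Sq([1])$, so (G4) gives $\Map(\Comp,\Sq\cD)\simeq\Map([1],\cD)$. Under this identification both restriction maps are the identity. The condition on a slice is invariant under transposing it and under reversing both directions. Reversing one direction gives, up to these operations, $r\Sq(\cD)\simeq\Sq(\cD)$.
\end{proof}

\section{The tangle hypothesis}

The proof of Theorem~\ref{tangle} has three steps.
\begin{enumerate}
\item Any local kind of geometric data on $\RR^N$ has an $N$-uple space of cells. This construction takes covers to colimits, up to local equivalence (Lemma~\ref{locality}).
\item Submersions whose derivative is confined to a contractible set can be replaced by linear ones (Theorem~\ref{flat}).
\item The cubical space of framed tangles is therefore locally equivalent to a single $k$-cube with collapsed boundary. It has the same maps to $\square\cC$ as its core.
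\end{enumerate}

\subsection{Fields and their cells}

\begin{definition}
A \emph{field} $\cF$ on $\RR^N$ assigns a set of \emph{sections} to each compact polyhedron $S$ of parameters and each open $U\subset S\times\RR^N$. It is a sheaf in $U$, with pullbacks along continuous maps of polyhedra. Each section comes with closed sets $\Sigma_K\subset U$ for $K\subset\{1,\dots,N\}$. These are compatible with pullback, increase with $K$, and satisfy $\Sigma_\emptyset=\emptyset$ and:
\begin{itemize}
\item[$(*)$] On each flat $\{s\}\times\{x_K=\mathrm{const}\}$, and for $j\notin K$, the values of $x_j$ on $\Sigma_{K\cup j}\smallsetminus\Sigma_K$ form a null set.
\end{itemize}
A \emph{subfield} is a subsheaf closed under pullback.
\end{definition}

In our examples, $\Sigma_K$ is the locus where a section is not transverse to the flats $\{x_K=\mathrm{const}\}$, and $(*)$ is Sard's theorem. A \emph{family of smooth maps} is smooth in $x\in\RR^N$, with all $x$-derivatives continuous in $(s,x)$.

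A \emph{grid} of degree $p$ consists of numbers $t_{j,0}\leq\dots\leq t_{j,p_j}$ for each $j$. Its \emph{box} is $\prod_j[t_{j,0},t_{j,p_j}]$, and its \emph{cuts} are the hyperplanes $x_j=t_{j,a}$. Let $K(x)$ be the set of directions in which $x$ lies on a cut. The grid is \emph{admissible} for a section if $x\notin\Sigma_{K(x)}$ for every $x$ in the box. This is an open condition.

A \emph{cell} is the germ of a section along the box of an admissible grid. Families of cells of degree $p$, parametrized by simplices, form a simplicial set $\Cub(\cF)_p$. Deleting and repeating cuts makes $\Cub(\cF)$ an $N$-uple space. In our examples families glue over finite complexes, so levelwise equivalences can be checked by deforming compact families.

\begin{lemma}[Locality]\label{locality}
Suppose every section of $\cF$ lies locally in one of the subfields $\cF_\alpha$. For a finite set $\sigma$ of indices, put $\cF_\sigma=\bigcap_{\alpha\in\sigma}\cF_\alpha$. Then
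\[
\colim_{\sigma\neq\emptyset}\Cub(\cF_\sigma)\longrightarrow\Cub(\cF)
\]
is a local equivalence.
\end{lemma}

\begin{proof}
We repeatedly use that a space is the homotopy colimit of any open cover closed under intersections \cite[Theorem A.3.1]{HA}. Let $X$ be a test object.

First fix one section, over $U\subset S\times\RR^N$. For open $V\subset U$, let $\Grid(V)_p$ be the space of pairs consisting of a parameter and an admissible grid whose box lies in $V$. We claim that $V\mapsto\Map(\Grid(V),X)$ is a sheaf.

Levelwise, $\Grid(V)$ is the colimit of its values on the products $S'\times J_1\times\dots\times J_N\subset V$ of an open set with open intervals. So it suffices to check descent on this basis. By the Lebesgue number lemma, its topology is generated by open covers of $S'$, increasing unions, and covers of one $J_j$ by two overlapping intervals $J',J''$. Such covers are stable under intersection with basic sets, and the first two kinds give levelwise open covers.

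For the third kind, fix the degrees in the directions other than $j$. Let $\Gamma$ be the space of parameters together with grids in those directions. Let $A\subset\Gamma\times J_j$ consist of the heights at which the cross-section of the box satisfies $x\notin\Sigma_{K(x)}$. Let $O\subset A$ consist of those at which it satisfies $x\notin\Sigma_{K(x)\cup j}$. Both sets are open, and $O$ is dense in each fiber of $A$ by $(*)$. Our simplicial space consists of the chains $t_0\leq\dots\leq t_p$ in a fiber of $O$ whose span lies in $A$. We make three reductions, each by a levelwise open cover.
\begin{itemize}
\item We may assume $A=\Gamma\times J$ for an interval $J$. There is nothing to prove unless $J$ meets $J'\cap J''$.
\item By density, we may shrink $\Gamma$ so that $O\supset\Gamma\times T_0$ for a nonempty open interval $T_0\subset J'\cap J''$.
\item We may assume $O=\Gamma\times T$, where $T\supset T_0$ is a finite union of open intervals.
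\end{itemize}
Let $[m]$ be the ordered set of components of $T$. The descent map is now levelwise equivalent to the product of $\Gamma$ with
\[
\Delta^{\{0,\dots,b\}}\underset{\Delta^{\{a,\dots,b\}}}{\amalg}\Delta^{\{a,\dots,m\}}\longrightarrow\Delta^m,\qquad a\leq b.
\]
The Segal condition inverts this map, proving the claim.

Now consider the category of tuples $(S,U,\phi,(U_\alpha))$, where $\phi$ is a section over $U=\bigcup U_\alpha$ lying in $\cF_\alpha$ over the open set $U_\alpha$. A morphism is a map of polyhedra that carries each $U_\alpha$ into its counterpart and under which the sections correspond. For every $\sigma$, including $\sigma=\emptyset$, the space $\Cub(\cF_\sigma)$ is levelwise the colimit of $\Grid(U\cap\bigcap_{\alpha\in\sigma}U_\alpha)$ over this category.

To see this, fix a family of cells over a simplex, and consider the category of ways to induce it from a tuple. Pulling back to the simplex, and then enlarging each $U_\alpha$ as far as possible, deforms this category to the poset of representatives of a germ. That poset is cofiltered, hence contractible. So the map in the lemma is a colimit of the local equivalences supplied by the claim.
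\end{proof}

\begin{observation}\label{constant}
Suppose the sections of $\cF$ come with continuous maps to a space $M$, such as their derivatives. Assume $M$ is a manifold or an open subset of a Banach space. For open $V\subset M$, let $\cF_V$ be the subfield where these maps take values in $V$. By locality, $V\mapsto\Map(\Cub(\cF_V),X)$ is a sheaf for each test object $X$.

Suppose that, locally on $M$, this sheaf inverts the inclusions in some basis of contractible sets closed under nonempty intersections. Then it is locally constant, so it inverts every inclusion of contractible open sets \cite[Appendix A]{HA}.
\end{observation}

\subsection{Flattening}

A \emph{wall system} on $\RR^k$ consists, for each $i\leq k$, of a closed interval $A_i\subset\RR$ and finitely many points of $A_i$, called \emph{walls}, which include its finite endpoints. A point $y$ is \emph{active} if $y\in\prod A_i$. Let $I(y)$ be the set of $i$ such that $y_i$ is a wall. We allow the positions $q$ of the walls to depend on the parameter, ranging over a convex set for each $i$.

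For a family $\phi$ of smooth maps to $\RR^k$, put
\[
\Sigma_K=\{x\mid \phi(x)\text{ is active, and }d\phi_{I(\phi(x))}\text{ is not onto on }\{dx_K=0\}\}.
\]
These sets are closed and satisfy $(*)$. Let $U$ be an open set of pairs $(q,y)$, and let $B\subset\Hom(\RR^N,\RR^k)$. The families with $\Sigma_\emptyset=\emptyset$, $(q,\phi)\in U$ and $d\phi\in B$ form a field. We write $\langle U,B\rangle$ for its $N$-uple space of cells.

A wall system is \emph{conical} if its only walls are at $0$. A direction is then \emph{marked} if it has a wall. A map $L\in\Surj_I$ is \emph{standard} if the $L_i$, for $i\in I$, are distinct coordinate functions up to sign. An inclusion $B\subset B'$ in $\Surj_I$ is \emph{good} if $B'$ is open and contractible, and $B$ is either open and contractible or a single standard map.

\begin{theorem}[Flattening]\label{flat}
Take a conical wall system with marked set $I$. For every good inclusion $B\subset B'$ in $\Surj_I$, the map $\langle\RR^k,B\rangle\to\langle\RR^k,B'\rangle$ is a local equivalence.
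\end{theorem}

The proof is an induction that uses three lemmas. The first passes from conical wall systems to general ones.

\begin{lemma}\label{walls}
Assume Theorem~\ref{flat} on $\RR^N$ for systems with at most $m$ marked directions. Take a wall system whose walls remain distinct. Suppose that $I(y)\subset I$ and $|I(y)|\leq m$ at all active points of $U$. Then $\langle U,B\rangle\to\langle U,B'\rangle$ is a local equivalence for every good inclusion in $\Surj_I$.
\end{lemma}

\begin{proof}
Consider the products $\prod U_i\subset U$, with $U_i$ a convex open set of pairs $(q_i,y_i)$, of the following two kinds: those with no active point, and those meeting at most $m$ walls, in distinct directions belonging to $I$. They cover $U$ and are closed under intersection. By locality we may assume $U$ is one of them.

If $U$ has no active point, discard the walls and choose any point of $U$. Otherwise choose a point of $U$ on all the walls that $U$ meets. In either case the system agrees on $U$ with a conical one, in coordinates measured from those walls. Contract $q$ and $\phi$ toward the chosen point, and contract $\RR^N$ and the grid by the same factor. This preserves $d\phi$ and admissibility, preserves $U$, and eventually moves any compact family into $U$. Hence $\langle U,B\rangle$ is levelwise equivalent to $\langle\RR^k,B\rangle$ for the conical system, naturally in $B$.
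\end{proof}

For the next two lemmas, fix a conical system with all $k\geq1$ directions marked. Write $\RR^N=\RR^k\times\RR^n$, with coordinates $(u,v)$, and put $H=\Hom(\RR^n,\RR^k)$. For $G\subset\GL_k$ and $E\subset H$, put
\[
B(G,E)=\{\Lambda\circ(1,-T)\mid\Lambda\in G,\ T\in E\}\subset\Surj.
\]
The following lemma carries out the principle stated in the introduction.

\begin{lemma}[Graphs]\label{graphs}
Assume Theorem~\ref{flat} on $\RR^n$. Let $U$ be $\RR^k$ or $\RR^k\smallsetminus0$, and let $E\subset H$ be $\{0\}$ or a nonempty convex open set. Then $\langle U,B(1,E)\rangle\to\langle U,B(1,H)\rangle$ is a local equivalence.
\end{lemma}

\begin{proof}
By locality we may instead take $U=\prod U_i$, where each $U_i$ is $\RR$, $(0,\infty)$ or $(-\infty,0)$. Put $P(E)=\langle U,B(1,E)\rangle$. A cell of $P(E)$ consists of a map $\phi=u-g(v)$ with $dg\in E$, a grid $q$ in the $u$-directions, and a grid in the $v$-directions.

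Give $\RR^k$ a new wall system: its walls are the entries of $q$, and its intervals are the difference sets $[q_{i,0},q_{i,p_i}]-A_i$. On a face where $u_i$ is free, that coordinate accounts for the surjectivity of $d\phi_i$. Therefore the full grid is admissible for $\phi$ exactly when the $v$-grid is admissible for $g$ with respect to the new system. The requirement that $\phi$ land in $U$ is an open condition on $(q,g(v))$. So each slice of $P(E)$ in the $v$-directions has the form $\langle U',E\rangle$ on $\RR^n$. In such a slice we may assume the walls are distinct, since any compact family can be perturbed to make them so. For the rest of the proof, the words ``wall'' and ``active'' and the symbols $I(y)$ and $\Surj_I$ refer to $g$.

Let $P^I(E)\subset P(E)$ consist of the cells with $I(y)\subset I$ at all active values $y$ of $g$. For nonempty convex $E$, the space $P^\emptyset(E)$ is levelwise independent of $E$: shrink the $v$-grid to one corner, and only $q$ and the value of $g$ there remain. Also $P(\{0\})=P^\emptyset(\{0\})$. So it suffices to show that $P^\emptyset(E)\to P(E)$ is a local equivalence for open $E$.

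In each slice, the fields defining the $P^I(E\cap\Surj_I)$ cover the field defining $P(E)$. Likewise the $P^\emptyset(E\cap\Surj_I)$ cover $P^\emptyset(E)$. Intersections have the same form, with a smaller $I$ and a smaller open subset of $\Surj_I$. By locality, it suffices to show that
\begin{equation}\label{key}
P^\emptyset(E)\longrightarrow P^I(E)
\end{equation}
is a local equivalence for all $I$ and all open $E\subset\Surj_I$. By locality again, we may take $E$ convex and nonempty.

Apply Lemma~\ref{walls} slice by slice. Up to local equivalence, neither side of \eqref{key} changes if $E$ is enlarged to another convex open subset of $\Surj_I$, or replaced by a standard map that it contains. Every component of $\Surj_I$ contains a standard $L$ with $L_i=0$ for $i\notin I$. We are thus reduced to $E=\{L\}$ for such an $L$.

Now $g_i=a_i\pm v_{j(i)}$ for $i\in I$, and $g_i=a_i$ otherwise, with $a_i$ constant. Let $Y_i$ be the space of choices of $a_i$, a grid in direction $u_i$ and, if $i\in I$, a grid in direction $v_{j(i)}$. We require that $\phi_i$ land in $U_i$ and that $g_i$ avoid the walls at the vertices of the grid. Let $Y_i^0\subset Y_i$ be the part where $g_i$ avoids the walls on the whole box. Let $Z_i\subset Y_i^0$ be the part where it avoids the $i$th active interval.

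If $i\in I$ and $U_i=\RR$, then $Y_i$ consists of planar grids whose vertices avoid a diagonal line. Record the side of the line on which each vertex lies. Every monotone pattern is realized by a nonempty convex set of choices. So $Y_i^0\to Y_i$ is levelwise equivalent to $\Delta^1\to\Comp$, up to reversing a direction. In all other cases $Y_i^0=Y_i$.

The image of a box under $g$ is a product of intervals. Hence $P^I(\{L\})$ is the union of two levelwise open subspaces: the cells with no active value, and $\boxtimes_iY_i$. (Unused directions contribute contractible factors.) Their intersection is the union over $i$ of the products with $i$th factor replaced by $Z_i$. The same description holds for $P^\emptyset(\{L\})$, with $Y_i^0$ in place of $Y_i$. So \eqref{key} is a colimit of an identity map and of external products of local equivalences.
\end{proof}

The last lemma normalizes $\partial_u\phi$ near the zero set.

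\begin{lemma}[Twisting]\label{twist}
Let $G\subset\GL_k$ be open and contractible, let $\Lambda\in G$, and let $E\subset H$ be open. Then the following square is a local pushout:
\[
\begin{CD}
\langle\RR^k\smallsetminus0,B(\Lambda,E)\rangle @>>> \langle\RR^k,B(\Lambda,E)\rangle\\
@VVV @VVV\\
\langle\RR^k\smallsetminus0,B(G,E)\rangle @>>> \langle\RR^k,B(G,E)\rangle.
\end{CD}
\]
\end{lemma}

\begin{proof}
By locality, the pushout is locally equivalent to the space of those cells in the lower right corner for which $\partial_u\phi\equiv\Lambda$ near $W=\phi^{-1}(0)$. We deform any compact family of cells into this subspace, by a deformation that preserves the subspace.

Near $W$, write $W$ locally as a graph $u=g(v)$, and put $\psi=u-g(v)$. Then $dg\in E$, and $\phi=M\psi$, where
\[
M(u,v)=\int_0^1\partial_u\phi\bigl(g(v)+\tau\psi,\,v\bigr)\,d\tau
\]
lies in $G$ near $W$. Choose a smooth contraction $h\colon G\times[0,1]\to G$ from the identity to $\Lambda$, fixing $\Lambda$. Choose a logarithmic cutoff $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\delta,\infty)$, and satisfies $r|\chi'(r)|\leq\delta$. Put
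\[
\phi_\tau=h\bigl(M,\tau\chi(|\psi|)\bigr)\,\psi\quad\text{near }W,\qquad\phi_\tau=\phi\quad\text{elsewhere}.
\]
Where $|\psi|\leq\delta$, we have $d\phi_\tau=h\cdot d\psi+O(\delta)$, and $h\cdot d\psi$ stays in a fixed compact subset of $B(G,E)$. So $d\phi_\tau\in B(G,E)$ for small $\delta$.

Since all directions are marked, $d\psi$ is onto on each face of the grid at the points of $W$ on that face. By compactness it is uniformly so at the points of the face where $|\psi|\leq\delta$. The same is then true of $d\phi_\tau$, so the grid stays admissible.

The zero set does not change, and $\phi_1=\Lambda\psi$ near it. Finally, if $\partial_u\phi\equiv\Lambda$ near a point of $W$, then $M\equiv\Lambda$ and $\phi_\tau=\phi$ near that point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
We induct on $N$, and then on $|I|$. When $B$ is the product of a set of marked components with a convex set of unmarked ones, the unmarked components of $\phi$ are a convex choice. So by Observation~\ref{constant} we may assume that all directions are marked. The case $k=0$ is then trivial, so let $k\geq1$.

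Fewer than $k$ walls meet at any point of $\RR^k\smallsetminus0$. By induction and Lemma~\ref{walls},
\begin{equation}\label{punctured}
\langle\RR^k\smallsetminus0,-\rangle\text{ takes good inclusions to local equivalences.}
\end{equation}
Lemma~\ref{graphs} is also available, since $n<N$.

Let $L\in\Surj$. After permuting and reversing the coordinates of $\RR^N$, we have $L=\Lambda_0\circ(1,-T_0)$ with $\det\Lambda_0>0$, and $L=(1,0)$ if $L$ is standard. Choose a contractible open $G_0\subset\GL_k$ containing $\Lambda_0$ and $1$. For nonempty convex open sets $G\subset G_0$ and $E\subset H$, consider
\[
\langle\RR^k,B(G,E)\rangle\longrightarrow\langle\RR^k,B(G_0,E)\rangle\longrightarrow\langle\RR^k,B(G_0,H)\rangle.
\]
Lemma~\ref{twist}, with any $\Lambda\in G$, writes the first two terms as pushouts that differ only in the lower left corner. So the first map is a local equivalence by \eqref{punctured}. Lemma~\ref{twist} with $\Lambda=1$ writes the last two terms as pushouts whose corners are compared by \eqref{punctured} and Lemma~\ref{graphs}. So the second map is a local equivalence too.

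The sets $B(G,E)$ form a basis near $L$ that is closed under nonempty intersections. Observation~\ref{constant} now proves the theorem for open $B$.

Finally, the pushout with $\Lambda=1$, together with \eqref{punctured} and the case $E=\{0\}$ of Lemma~\ref{graphs}, shows that $\langle\RR^k,\{(1,0)\}\rangle\to\langle\RR^k,B(G_0,H)\rangle$ is a local equivalence. With the open case, this proves the theorem when $B$ is a standard map.
\end{proof}

\subsection{The category of tangles}

Put $N=n+k$, and let $L_0\colon\RR^N\to\RR^k$ be the projection onto the first $k$ coordinates. Let $\Xi$ be the space of paths in $\Surj$ starting at $L_0$. A \emph{framed tangle} in an open subset of $\RR^N$ is a closed submanifold $W$ of codimension $k$, with a continuous map $\xi\colon W\to\Xi$ whose endpoint at $x$ has kernel $T_xW$. Taking kernels is a fibration from $\Surj$ to the Grassmannian, so $\xi$ amounts to a nullhomotopy of the Gauss map.

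Framed tangles form a field $\cT$. Its families are those given locally as zero sets of families of submersions. Its set $\Sigma_K$ is the locus where $W$ is not transverse to $\{x_K=\mathrm{const}\}$.

\begin{definition}
Put $Y=\Cub(\cT)$ and $\Tang=\core Y$. Both are pointed by the empty tangle.
\end{definition}

We recall why this is the usual Segal object; compare \cite{CS}. By openness we may assume that the cuts of a grid are distinct. By reparametrizing each coordinate we may assume they are fixed, the framing being carried along by path lifting in $\Xi\to\Surj$. For a fixed grid, cells glue strictly along a common cut. Restriction to a union of faces is a fibration, by the isotopy extension theorem for face-preserving isotopies and by path lifting.

Hence $Y$ is Segal in each direction. For the same reason, the homotopy pullbacks defining the successive $c_{jl}$ are computed by strict conditions: applying $c_{jl}$ amounts to requiring that the tangle be invariant under translation in $x_l$ near its $x_j$-cuts.

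\begin{remark}\label{models}
In \cite{AF1} the same tangles are presented as a Segal sheaf on $\Theta_N$, whose value on a pasting diagram is the space of framed tangles in it. The pasting diagram of multidegree $p$ is the box with each $x_j$-cut collapsed in the later directions. Tangles in it are the cells of $\core Y$ just described. We identify the two presentations in this way, and use no result of \cite{AF1}.
\end{remark}

\begin{lemma}\label{globes}
If $\cC$ has adjoints, then $\Map(-,\square\cC)$ inverts $\core Y\to Y$.
\end{lemma}

\begin{proof}
Let $Y'$ be the stage in the construction of the core just before $c_{jl}$ is applied. By Proposition~\ref{nerve} and Lemma~\ref{fold}, it suffices to show that every slice of $Y'$ in the directions $j,l$ has companions.

A vertical arrow has $p_j=0$, and there $Y'$ is already constant in the directions after $l$. So we may take the degrees in those directions to be $0$. The only conditions then imposed are invariance in $x_l$ near the $x_i$-cuts for $i<j$. Using collars, represent the arrow by such a tangle $W$ that is also invariant in $x_j$, and invariant in $x_l$ where $|x_l|\geq1$. Take its $x_l$-cuts to be at $\pm2$.

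Let $b_\tau$ be the shear replacing $x_l$ by $x_l+\tau x_j$. Put $W'=b_1^{-1}W$, framed by the paths $\tau\mapsto\xi(\tau)\circ b_\tau$. Outside the strip $|x_j+x_l|\leq1$, and near the $x_i$-cuts for $i<j$, it is invariant in both $x_j$ and $x_l$. So every grid in the $(x_j,x_l)$-plane whose vertices avoid the strip makes $W'$ a cell of $Y'$.

Recording the side of each vertex shows that these grids form a $2$-uple space levelwise equivalent to $\Comp$. We obtain a map from $\Comp$ to the slice. Its vertical arrow is the germ of $W'$ along $x_j=0$, which is joined to the given arrow by shrinking the shear.
\end{proof}

\subsection{Proof of the tangle hypothesis}

Let $Q$ be the pointed $N$-uple space $(\Delta^1/\partial\Delta^1)^{\wedge k}$ in the first $k$ directions, taken constant in the others. The tangle $L_0^{-1}(0)$, with the constant framing, gives a pointed map $Q\to Y$.

\begin{prop}\label{cube}
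The map $Q\to Y$ is a local equivalence.
\end{prop}

\begin{proof}
Let $\widetilde\cT$ be the field of pairs $(\phi,\xi)$ of the following kind. The map $\phi$ is continuous with values in $\RR^k\cup\{\infty\}$. Where it is finite, it is a family of smooth maps, and $\xi$ is a continuous lift of $d\phi$ to $\Xi$.

Taking zero sets gives a levelwise equivalence $\Cub(\widetilde\cT)\to Y$, by the Pontryagin--Thom construction. Indeed, take a compact family of tangles. The germs along $W$ of defining functions, with derivative close to the endpoint of $\xi$, form a convex set. It is nonempty by a partition of unity, and $\xi$ follows by path lifting. To pass between such germs and functions on the whole box, compose with a self-map of $\RR^k\cup\{\infty\}$ that is the identity near $0$, expands a small ball onto $\RR^k$, and sends the rest to $\infty$. These self-maps are joined to the identity by letting the ball grow.

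The field $\widetilde\cT$ is covered by the subfields $\{\phi\neq0\}$ and $\{\phi\neq\infty\}$. The cells of the first form a levelwise contractible space, by scaling $\phi$ to $\infty$. For the second, take the conical wall system with every $A_i=\{0\}$. For open $V\subset\Xi$, write $\langle U,V\rangle$ for the cells with $\phi\in U$ and $\xi\in V$. Locality gives a local equivalence
\[
*\underset{\langle\RR^k\smallsetminus0,\,\Xi\rangle}{\amalg}\langle\RR^k,\Xi\rangle\longrightarrow Y.
\]

Now $\Xi$ is a contractible open subset of a Banach space of paths, and the endpoint map is affine and open. If $V\subset\Xi$ is convex and open, then so is its image $B$. The lifts to $V$ of a derivative in $B$ form a nonempty convex set, by a partition of unity. So $\langle U,V\rangle\simeq\langle U,B\rangle$ levelwise. Theorem~\ref{flat}, statement \eqref{punctured} and Observation~\ref{constant} therefore allow us to replace $\Xi$ by $\{L_0\}$ in both terms of the pushout.

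A cell of $\langle\RR^k,\{L_0\}\rangle$ is a grid together with a map $\phi=L_0-a$, where $a\in\RR^k$. Admissibility says that $a$ lies either outside the $k$-dimensional box, or in the interior of one of its $p_1\cdots p_k$ pieces. Cells of the first kind form $\langle\RR^k\smallsetminus0,\{L_0\}\rangle$. Each piece contributes one further contractible component. So the pushout is $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tangle} on spaces of objects]
The spaces $\Tang$ and $Q$ are globular, and $\core\square\cC=\cC$. Lemma~\ref{globes} and Propositions~\ref{nerve} and~\ref{cube} give
\begin{align*}
\Map_*(\Tang,\cC)&\simeq\Map_*(\core Y,\square\cC)\simeq\Map_*(Y,\square\cC)\\
&\simeq\Map_*(Q,\square\cC)\simeq\Map_*(Q,\cC)=\kEnd_\cC(\uno).
\end{align*}
The composite is evaluation at $\{0\}\subset\RR^k$. Higher morphisms are treated in \S\ref{enrich}.
\end{proof}

\section{The cobordism hypothesis}

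\subsection{Construction of the bordism category}
Write $T_k=\Tang$. A tangle of codimension $k$ misses every admissible box of dimension less than $k$. So $T_k$ has a contractible space of $i$-morphisms for $i<k$. It is therefore the $k$-fold delooping of the $\cE_k$-monoidal $n$-fold Segal space $\Omega^kT_k$.

Sending $W$ to $\{0\}\times W$ gives pointed maps $T_k\to\Omega T_{k+1}$, and hence $\cE_k$-monoidal maps $\Omega^kT_k\to\Omega^{k+1}T_{k+1}$. As in \cite{AF1},
\[
\Bord=\colim_k\Omega^kT_k.
\]
The terms from the $k$th onward form a diagram of $\cE_k$-algebras, and forgetful functors preserve filtered colimits. So the colimit has compatible $\cE_k$-structures for all $k$, which is to say a symmetric monoidal structure. Its morphisms are manifolds with corners embedded in $\RR^\infty\times\RR^n$, with a nullhomotopy of the Gauss map to $\mathsf{BO}(n)$. These are the usual $n$-framed bordisms.

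\subsection{Proof of the cobordism hypothesis}

\begin{proof}[Proof of Theorem~\ref{main} on spaces of objects]
Since $\fX$ has duals and adjoints, the pointed $(\infty,n+k)$-category $\fB^k\fX$ has adjoints, and its space of $k$-endomorphisms is $\obj(\fX)$. The diagonal is cofinal among pairs $k\leq l$, so
\begin{align*}
\Map^\otimes(\Bord,\fX)&\simeq\lim_k\,\lim_{l\geq k}\Map_{\cE_k}(\Omega^lT_l,\fX)\\
&\simeq\lim_k\Map_{\cE_k}(\Omega^kT_k,\fX)\simeq\lim_k\Map_*(T_k,\fB^k\fX).
\end{align*}
By the tangle hypothesis, evaluation at the point identifies each term of the last tower with $\obj(\fX)$. These evaluations are compatible, because $T_k\to\Omega T_{k+1}$ preserves the point.
\end{proof}

\section{Enrichments}\label{enrich}

It remains to see that the functor categories in Theorems~\ref{main} and~\ref{tangle} are spaces. We use the definitions of \cite{AF1}. The category $\Fun_*$ is the pointed version of the Cartesian internal hom, and $\Fun^\otimes(\mathfrak Z,\fX)=\lim_k\Fun_*(\fB^k\mathfrak Z,\fB^k\fX)$. The following lemma therefore completes both proofs.

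\begin{lemma}
Let $T$ and $\cC$ be pointed higher categories, and suppose every object of $T$ is equivalent to its base point. Then $\Fun_*(T,\cC)$ is a space.
\end{lemma}

\begin{proof}
Let $i\geq1$, let $x$ and $y$ be objects of $\cC$, and put $\mathcal H=\Hom_\cC(x,y)$. The cell $c_i$ is the suspension of $c_{i-1}$. So the category of morphisms between the constant diagrams at $x$ and $y$ in $\Fun(c_i,\cC)$ is $\mathcal H\times_{\Fun(c_{i-1},\mathcal H)}\mathcal H$. This equals $\mathcal H$, because $c_{i-1}\to*$ is a localization and hence an epimorphism.

Thus $\cC\to\Fun(c_i,\cC)$ is fully faithful, and by the hypothesis on $T$,
\[
\Map_*(T,\cC)\simeq\Map_*\bigl(T,\Fun(c_i,\cC)\bigr).
\]
The right side is the space of $i$-morphisms of $\Fun_*(T,\cC)$, so all of these are identities up to equivalence.
\end{proof}

\begin{remark}
Theorem~\ref{main} also holds when the morphisms of $\Fun^\otimes$ are taken to be arbitrary monoidal transformations. Every object $b$ of $\Bord$ has a dual $b^\vee$, exhibited by bent intervals. By naturality with respect to evaluation and coevaluation, the transpose of the component at $b^\vee$ is inverse to the component at $b$. This is the usual formal argument; compare \cite[Remark 2.4.7]{Lu}.
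\end{remark}

\end{document}
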